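\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\bN}{\mathbf N}
\newcommand{\bM}{\mathbf M}
\newcommand{\be}{\mathbf e}
\newcommand{\unit}{\mathbf 1}
\newcommand{\iu}{\mathtt i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\frs}{\mathfrak s}
\newcommand{\chY}{\check Y}
\newcommand{\hGamma}{\widehat\Gamma}
\newcommand{\QA}{Q_{\rm A}}
\newcommand{\QB}{Q_{\rm B}}
\DeclareMathOperator{\Mir}{Mir}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
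\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Quantum Cohomology and Periods beyond the Toric Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Iritani identified the A-periods of a toric Calabi-Yau hypersurface with periods of its Batyrev mirror, for K\"ahler parameters and $K$-classes coming from the ambient space. For smooth mirror pairs of any dimension $\ge 3$, we extend this identity to the non-toric K\"ahler parameters, which correspond to non-polynomial deformations of the mirror, and to all line bundles. For every four-dimensional reflexive polytope we obtain an isomorphism of polarized variations of $\Z$-Hodge structure, in all moduli directions, between the even quantum cohomology with its $\hGamma$-integral structure and the third cohomology of the mirror.
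\end{abstract}
\maketitle

\section{Introduction}
Let $Y$ be a Calabi-Yau manifold of dimension $d$. The quantum product defines a flat connection on the trivial bundle with fiber $H^{\rm ev}(Y)$ over $H^2(Y)$. A class $\cE$ in the topological $K$-group $K(Y)$ determines, through the Gamma class, a flat section $\frs(\cE)$. Its pairing with the unit is the \emph{A-period} $\Pi(\unit,\cE)(\tau)$, $\tau\in H^2(Y)$. Mirror symmetry predicts that $\tau$ parametrizes all complex deformations of a mirror $\chY$, and that A-periods are integrals of a volume form over integral cycles.

Let $Y\subset X$ and $\chY\subset\check X$ be a Batyrev mirror pair of toric hypersurfaces \cite{Bat}. Iritani \cite[Theorems 1.1, 6.9, 6.10]{Iri} proved the prediction when $\tau$ is restricted from $X$, and $\cE$ is either restricted from $X$ or the class of a point. In general this covers only a part of the moduli. A toric divisor may cut $Y$ in several components, which give \emph{non-toric} classes in $H^2(Y)$. On the other side, $\chY$ has \emph{non-polynomial} deformations, which leave $\check X$ \cite{Mav}. The hypergeometric series of Givental's mirror theorem \cite{Giv} have no variables for these directions. Question 3 of \cite{Iri} asks for a mirror isomorphism beyond the ambient part.

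\begin{theorem}[Theorems \ref{thm:periods}, \ref{thm:lattice}]
\label{thm:main}
Let $(Y,\chY)$ be a Batyrev mirror pair of Calabi-Yau manifolds of dimension $d\ge3$. If $d\ge4$, assume as in \cite{Iri} that the lattice points of the fan polytope of $X$ generate the lattice. There exist ample classes $p_1,\dots,p_\kappa$ generating $H^2(Y;\Z)/{\rm torsion}$ and a flat projective family $\{Z_q\}$ over a polydisc $U\subset\C^\kappa$ with the following properties. Put $\tau=\sum_jp_j\log q_j$, and let $U^\circ\subset U$ be the locus where $\prod_jq_j\neq0$ and $Z_q$ is smooth.
\begin{enumerate}
\item The family contains an open part of Batyrev's family of hypersurfaces $\chY$, and on this part $\tau$ is the usual mirror map. The Kodaira-Spencer map is surjective at every point of $U^\circ$.
\item Over the universal cover of $U^\circ$ there are holomorphic volume forms $\Omega_q$ on $Z_q$ such that
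\[
\Pi(\unit,\cE)(\tau)=\int_{C_\cE}\Omega_q
\]
for a flat family of integral cycles $C_\cE$, whenever $\cE$ lies in the subgroup of $K(Y)$ generated by $\cO_{\rm pt}$ and all line bundles on $Y$. In particular these A-periods converge.
\item If $d=3$, the same holds for every $\cE\in K(Y)$. There is an isomorphism $H^{\rm ev}(Y)\cong H^3(Z_q)$ of polarized variations of Hodge structure which sends $\unit$ to $\Omega_q$ and $\frs(K(Y))$ onto $H^3(Z_q;\Z)/{\rm torsion}$.
\end{enumerate}
\end{theorem}

Every four-dimensional reflexive polytope gives a smooth pair. So (3) applies to all of Batyrev's threefolds, and answers Questions 1 and 3 of \cite{Iri} for them. We do not treat hypersurfaces with orbifold singularities, and for $d\ge4$ we do not determine the whole lattice.

We use no formula for the non-toric Gromov-Witten invariants. Instead we degenerate $Y$ and take roots of high order along the components of the central fiber. The quantum cohomology of this root stack produces a graded ring $R$ and a $D$-module on the cone over $\Proj R$. Comparing two Hilbert polynomials, we find that up to codimension two this is the $D$-module of volume forms. It follows that the periods of $\Proj R$ solve the quantum differential equation of $Y$. Over the toric locus we identify $\Proj R$ with Batyrev's mirror. Iritani's theorem then serves as the initial condition for the integral structure.

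The ring $R$ follows the intrinsic mirror construction of Gross-Siebert \cite{GS}, in the root stack version due to Tseng-You \cite{TY}; see also Johnston \cite{Joh} and You \cite{You}. The use of canonical co-ordinates to prove analyticity, and the torus bundles over graphs in Section \ref{sec:three}, go back to Ruddat-Siebert \cite{RS}. Asymptotic forms of the Gamma conjecture for toric hypersurfaces are studied tropically by Abouzaid-Ganatra-Iritani-Sheridan \cite{AGIS} and Yamamoto \cite{Yam}. Another approach to Hodge-theoretic mirror symmetry passes through Fukaya categories \cite{GPS}; homological mirror symmetry is proved for a large class of Batyrev pairs in \cite{GHHPS}.

\section{Preliminaries}

\subsection{A-Periods}
We follow the conventions of \cite{Iri}. The A-model connection on $H^{\rm ev}(Y)$ is $\nabla_V=\partial_V+V\circ_\tau$. The Hodge filtration is $F^{d-k}=H^{\le2k}(Y)$ and the polarization is $\QA(x,y)=(2\pi\iu)^d\int_Y((-1)^{\deg/2}x)\cup y$. Let $L_Y(\tau)\sim e^{-\tau}$ be the fundamental solution. The $J$-function $J=L_Y^{-1}\unit$ equals $\unit+\tau$ modulo $H^{\ge4}(Y)$. We set
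\[
\frs(\cE)=(2\pi\iu)^{-d}L_Y(\tau)\bigl(\hGamma_Y\cup(2\pi\iu)^{\deg/2}\ch(\cE)\bigr),\qquad
\Pi(\phi,\cE)=\QA(\phi,\frs(\cE)).
\]
Then $\QA(\frs(\cE),\frs(\cE'))=\chi(\cE,\cE')$, and the translation $\tau\mapsto\tau-2\pi\iu c_1(\mathcal L)$ acts by $\cE\mapsto\cE\otimes\mathcal L$. These objects are formal series until convergence is proved. On the B-side we use $\QB(\omega,\omega')=(-1)^{d(d-1)/2}\int\omega\cup\omega'$.

\subsection{Batyrev Mirror}
Let $\bN$, $\bM$ be dual lattices of rank $n=d+1\ge4$, and let $\Delta\subset\bN_\R$, $\Delta^*\subset\bM_\R$ be dual reflexive polytopes. The letters $b$ and $m$ denote non-zero lattice points of $\Delta$ and $\Delta^*$. Let $\Sigma$, $\check\Sigma$ be projective simplicial refinements of the face fans, having all these points as rays. They define toric orbifolds $X$, $\check X$. Let $Y\subset X$ be a general anticanonical hypersurface and let $\chY_a\subset\check X$ be the closure of
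\[
\{W_a=1\},\qquad W_a(t)=\sum_ba_bt^b .
\]
It carries the volume form $\Omega_a=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_n}{t_n}/dW_a$. We assume that $Y$ and the general $\chY_a$ are manifolds, which is automatic for $d=3$. By \cite[Theorem 4.4.3]{Bat},
\begin{equation}
\label{eq:hodge}
h^{1,1}(Y)=h^{d-1,1}(\chY_a)=\dim H^1(T\chY_a).
\end{equation}

Let $Y^\circ$ be the intersection of $Y$ with the open torus. By the Lefschetz theorem for tori (see \cite[Section 6.3]{Iri}), $H^2(Y^\circ;\Z)$ is the $H^2$ of the torus. It is torsion free of weight four, so $H^2(Y;\Z)$ restricts to zero on $Y^\circ$. Therefore the components of $Y\setminus Y^\circ$ generate $H^2(Y;\Z)$.

Let $H_{\rm amb}\subset H^{\rm ev}(Y)$ be the image of $H^*(X)$, and let $\varsigma(a)\in H^2_{\rm amb}$ be the mirror map. Since the ring $H_{\rm amb}$ is generated by divisors, the connection $\varsigma^*H_{\rm amb}$ is generated by $\unit$.

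\begin{theorem}[Iritani]
\label{thm:ambient}
Suppose that $\Delta\cap\bN$ generates $\bN$ or that $d=3$. For general $a$ near the large radius limit there is a flat embedding $\Mir\colon\varsigma^*H_{\rm amb}\to H^d(\chY_a)$ preserving the pairings. It sends $F(a)\unit$ to $\Omega_a$, where $F(a)$ tends to $1$ in the limit. It sends $\frs(\cO_Y)$ and $\frs(\cO_{\rm pt})$ to integral classes.
\end{theorem}
\begin{proof}
The first case is \cite[Theorems 6.9, 6.10]{Iri}. The two classes are dual to compact cycles in the torus, the first of which is the positive real locus.

Let $d=3$, and let $\Delta\cap\bN$ generate a sublattice of index $g$. This sublattice gives an \'etale cover $Y'\to Y$ and a map $\pi\colon\chY_a\to\chY'_a$, both of degree $g$. The theorems of \cite{Iri}, which allow orbifolds, apply to $(Y',\chY'_a)$. Rational curves lift to $Y'$, so $Y$ and $Y'$ have the same ambient connection, and $\QA'=g\QA$. Then $\Mir=g^{-1}\pi^*\Mir'$ preserves the pairings and sends $F\unit$ to $\Omega_a$. The integrals of $\Mir(\phi)$ over the positive real locus and over the preimage of the second cycle are $\Pi(\phi,\cO_Y)$ and $\Pi(\phi,\cO_{\rm pt})$. Compact cycles in the torus are dual to classes in the residue part of $H^3(\chY_a)$ \cite[Section 6.3]{Iri}. This part has rank $2+2\dim H^2_{\rm amb}$ by \cite[Sections 4.3, 4.4]{Bat}, so it equals the image of $\Mir$.
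\end{proof}

\section{Root Stacks of a Degeneration}
\label{sec:root}
In this section we attach a formal family to a degeneration of $Y$ and calculate its periods. Let $\cY$ be a smooth Deligne-Mumford stack of dimension $n$ whose coarse space is projective over a smooth curve with local co-ordinate $s$. We always restrict $\cY$ to a small disc around $s=0$, and assume the following.
\begin{itemize}
\item $K_\cY$ is trivial, the fibers over $s\ne0$ are manifolds, and $Y$ is one of them.
\item The central fiber $D=D_1+\dots+D_\ell$ is reduced with simple normal crossings. Every non-empty $D_J=\bigcap_{i\in J}D_i$ is connected and has trivial generic stabilizer.
\item The dual complex of $D$ is a triangulated $d$-sphere.
\end{itemize}
Fix relatively ample line bundles $p_1,\dots,p_\kappa$ on $\cY$.

\subsection{States}
Let $\cY_r$ be obtained from $\cY$ by taking $r$-th roots of all $D_i$, and let $H_r$ be its even Chen-Ruan cohomology. On a sector of $\cY_r$, the stabilizer acts on the root of $\cO(D_i)$ by $e^{2\pi\iu\mu_i/r}$ with $\mu_i\in[0,r)\cap\Q$. A \emph{state} is a homogeneous rational class $x$ on a single sector. We call $\mu$ its \emph{contact vector} and $|x|=\sum_i\mu_i$ its \emph{level}. Its \emph{weight} $w(x)$ is defined by
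\[
\deg x=w(x)+|x|/r,
\]
where from now on $\deg$ is half the Chen-Ruan degree. The states with given contact vector, and their weights, are the same for all large $r$.

A state is \emph{ordinary} if it lies over the untwisted sector of $\cY$. It then has the form $[\gamma]_\mu$ with $\mu\in\Z_{\ge0}^\ell$ and $\gamma\in H^{2w}(D_{\supp\mu})$, where $D_\emptyset=\cY$. Write $\vartheta^\mu=[1]_\mu$ and $\vartheta_i=[1]_{\be_i}$. The other states are \emph{exceptional}. They satisfy
\begin{equation}
\label{eq:exceptional}
w(x)\in\Z_{\ge1},\qquad |x|\in\Z_{\ge1},\qquad \#\supp\mu\le n-2 .
\end{equation}
Indeed, let $g\neq1$ stabilize a point of $\cY$, and let $D_J$ be the smallest stratum through this point. Since $g$ fixes $s$ and the volume form, it has determinant one on both the normal and the tangent space of $D_J$. It acts non-trivially on the tangent space, since $D_J$ has trivial generic stabilizer. It acts non-trivially on the normal space, since $\cY\setminus D$ is a manifold. This gives \eqref{eq:exceptional}.

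Genus zero stable maps to the fibers have proper evaluation maps, so they define a quantum product $*$ on $H_r$ \cite{AGV}. Set $\deg z=1$, $\deg\alpha_i=1-1/r$ and $\deg q_j=0$. We take the product at a parameter
\begin{equation}
\label{eq:slice}
\tau_r=\sum_jp_j\log q_j+\sum_i\alpha_i\vartheta_i+\tau_r'(q,\alpha).
\end{equation}
Here $\tau'_r$ is any rational power series of degree one which vanishes at $q=0$, subject to the condition that $\tau(q):=\tau_r|_Y$ is independent of $r$. By degree, $\tau_r'$ involves only ordinary states and $\tau(q)$ lies in $H^2(Y)$. The product is homogeneous, because $c_1(\cY_r)$ vanishes on curves in the fibers.

Exceptional insertions may produce fractional powers of $q$, with a denominator $e$ independent of $r$. Put $\Lambda_0=\C[\![q]\!]$ and $\Lambda=\C[\![q^{1/e}]\!]$. Let $K_0$, $K$ be the fraction fields and $\fm\subset\Lambda$ the maximal ideal. Write $\partial_i=\partial/\partial\alpha_i$ and $\delta_j=q_j\partial/\partial q_j$. The module $\cM_r=H_r\otimes\Lambda[z,\alpha]$ carries the commuting operators
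\[
\nabla_i=z\partial_i+(\partial_i\tau_r)*,\qquad \nabla'_j=z\delta_j+(\delta_j\tau_r)* .
\]

\begin{lemma}
\label{lem:classical}
Let $r$ be large and let $x$ be a state with contact vector $\mu$. If $\mu_i<r-1$, the Chen-Ruan product $\vartheta_ix$ is obtained by restricting $x$ to $D_i$ and raising $\mu_i$ by one. At $q=0$, the operator $\vartheta_i*$ preserves the span of the ordinary states and that of the exceptional states. Moreover, at $q=0$:
\begin{enumerate}
\item $\vartheta_i*x=\vartheta_ix$ if $|x|<r/2$, or if $x$ is ordinary and $\mu_i<r-1$;
\item $r\,\vartheta_i*[\gamma]_\mu=[\iota_*\gamma]_{\mu-(r-1)\be_i}-\alpha_i[\gamma]_{\mu-(r-2)\be_i}$ if $\mu_i=r-1$, where $\iota_*$ is the Gysin map.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider an invariant of degree zero with insertions $x$, $x'$ and $k_i$ copies of $\vartheta_i$, and put $k=\sum k_i$. The states $x$, $x'$ must lie over mutually inverse sectors of $\cY$. The obstruction bundle comes only from the directions normal to the $D_i$. Its $i$-th summand is zero or has rank $(\mu_i+\mu'_i+k_i)/r-1$. For $k=1$ we get the Chen-Ruan product as stated, and the first term of (2).

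In general the invariant vanishes unless the total rank is at least $\dim\overline M_{0,k+2}=k-1$. For $k\ge2$ this is impossible when $|x|<r/2$. For ordinary states the $i$-th rank is at most $1+(k_i-2)/r$, which leaves only the case $k=k_i=2$, $\mu_i=\mu_i'=r-1$. That invariant is the pairing of $x$ and $x'$ times a constant depending only on $r$. The constant is read off from $[\C/(\Z/r)]$. By the mirror theorem \cite{CCIT}, its $J$-function is annihilated by $r(z\partial_\alpha)^r+z\alpha\partial_\alpha-D$, where $D$ is the equivariant class of the origin of the coarse space. This gives (2).
\end{proof}

\subsection{Solutions for Large $r$}
Let $\mathsf F=(H_D^{\rm ev}(\cY)\oplus H^{\rm ev}(Y))[\alpha^{\pm},\log\alpha]$, where $H_D$ is cohomology with support in $D$. We grade it by the \emph{$\alpha$-degree}, with $\log\alpha_i$ of $\alpha$-degree zero. Put $\alpha^{D/z}=\exp(\sum_iD_i\log\alpha_i/z)$ and define $q^{p/z}$ likewise. Define a $\C[z,\alpha]$-linear map $I^0\colon H_r[z,\alpha]\to\mathsf F[z^\pm]$ which vanishes on exceptional states and satisfies
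\begin{align*}
I^0([\gamma]_0)&=\bigl((\alpha^{D/z}-1)\gamma,\ \gamma|_Y\bigr),\\
I^0([\gamma]_\mu)&=\Bigl(\alpha^{D/z-\mu}\,\iota_*\gamma\prod_{i\in\supp\mu}\prod_{k=1}^{\mu_i-1}(D_i-kz),\ 0\Bigr),\qquad\mu\ne0 .
\end{align*}
We shall construct functions $I_x\in q^p\,\mathsf F[\![q^{1/e}]\!]$, depending linearly on the state $x$. Given these, set
\[
F_kM_L=\text{the $\Lambda$-span of }\{\alpha^vI_x:\ v\in\Z^\ell_{\ge0},\ |v|+w(x)\le k,\ |x|-|v|=L\}.
\]
This is a finitely generated $\Lambda$-module. Put $M_L=\bigcup_kF_kM_L$, $M=\bigoplus_LM_L$ and $I=I_{\unit}$.

\begin{proposition}
\label{prop:solutions}
There exist functions $I_x$ with the following properties.
\begin{enumerate}
\item $I_x$ has $\alpha$-degree $-|x|$, and $q^{-p}I_x$ has constant term $I^0(x)|_{z=1}$. The $H^{\rm ev}(Y)$-component of $I_x$ is $L_Y(\tau(q))^{-1}(x|_Y)$.
\item $\partial_iI_x\equiv I_{\vartheta_ix}$ modulo $\fm F_{w(x)}M_{|x|+1}$, and $\delta_jI_x\equiv I_{p_jx}$ modulo $\fm F_{w(x)+1}M_{|x|}$.
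\item If $x=[\gamma]_\mu$ and $\mu_i\ge1$, then $\alpha_iI_x\equiv I_{x'}$ modulo $\fm F_{w(x)+1}M_{|x|-1}$, where
\[
x'=[\iota_*\gamma]_{\mu-\be_i}\ \text{ if }\mu_i=1,\qquad x'=[(D_i-\mu_i+1)\gamma]_{\mu-\be_i}\ \text{ if }\mu_i\ge2.
\]
\item Let $G$ be a homogeneous polynomial with coefficients in $\Q[q]$. If $G(\nabla_1,\dots,\nabla_\ell)\unit$ vanishes on a rational linear subspace $T$ of the $q$-space for all large $r$, then so does $G(\partial_1,\dots,\partial_\ell)I$.
\end{enumerate}
\end{proposition}
\begin{proof}
There is a unique operator $S={\rm id}+O(q)$ on $\cM_r$, with coefficients in $z^{\pm1}$, such that $S\nabla'_j=(z\delta_j+p_j)S$. It is homogeneous. Its coefficient of $q^\beta$ is found from the earlier ones by inverting $z\beta_j+\operatorname{ad}p_j$, and $(\operatorname{ad}p_j)^{2n+1}=0$. Hence \emph{modulo $\fm^N$, the order of the pole of $S$ at $z=0$ is bounded independently of $r$}. The operator $S\nabla_iS^{-1}$ commutes with all $z\delta_j+p_j$, so it is independent of $q$ and equals $\nabla_i|_{q=0}$.

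Work modulo $\fm^N$, and let $C$ denote constants independent of $r$. By Lemma \ref{lem:classical}, $I^0$ intertwines $\nabla_i|_{q=0}$ with $z\partial_i$ up to $O(z^{r-C})$. Indeed it annihilates the right-hand side of (2) in that lemma, and $I^0([\gamma]_\mu)=O(z^{\mu_i-C})$. So the map $q^{p/z}I^0S$ intertwines $\nabla'_j$ with $z\delta_j$, and $\nabla_i$ with $z\partial_i$ up to $O(z^{r-C})$. Put $\nu=\lfloor r/4\ell\rfloor$, and let $\cK\subset\cM_r$ be the $\Lambda[z,\alpha]$-submodule generated by the images of the $\nabla_i^{\nu}$. On $\cK$ our map is $O(z^{\nu-C})$.

Fix integers $k$, $L$. For $y\in\cM_r$ of degree $k+L/r$, consider the part of $q^{p/z}I^0Sy$ of $\alpha$-degree $-L$. By homogeneity it contains no power of $z$ above $z^{k+L}$, so for large $r$ the errors above do not affect it. Let $I^{(r)}(y)$ be its value at $z=1$. Then $I^{(r)}$ turns $\nabla_i$, $\nabla'_j$, $\alpha_i$, $z$ into $\partial_i$, $\delta_j$, $\alpha_i$, $1$, and it annihilates $\cK$.

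A state with $\mu_i>\nu$ is a Chen-Ruan multiple of $\vartheta_i^\nu$. By the graded Nakayama lemma, $\cM_r/\cK$ is therefore generated by states of level at most $r/4$. Comparing degrees, we see that for large $r$ its part of degree $k+L/r$ is spanned over $\Lambda$ by
\begin{equation}
\label{eq:span}
z^{k-|v|-w(x)}\alpha^vx,\qquad |v|+w(x)\le k,\quad |x|-|v|=L .
\end{equation}
Together with Lemma \ref{lem:classical}\,(1), this gives (2) for $I^{(r)}$. For $x$ as in (3), Lemma \ref{lem:classical} gives $r\nabla_i^{r-1}x=x'-\alpha_ix$ at $q=0$, $z=1$. The left-hand side lies in $\cK$, so \eqref{eq:span} gives (3) for $I^{(r)}$. Restriction to $Y$ intertwines the quantum connections, which gives (1). Property (4) is clear.

It remains to remove $r$. The bound on the poles of $S$ bounds the powers of $\alpha$ in $Sx$. So each coefficient of $q^{-p}I^{(r)}(x)$ lies in a finite dimensional rational subspace of $\mathsf F$ independent of $r$. Choose a ring homomorphism $\Lim\colon\Q^{\mathbb N}\to\C$ vanishing on sequences of finite support. It exists because a countable ultrapower of $\Q$ embeds in $\C$. Define $I_x=\Lim_rI^{(r)}(x)$ coefficientwise. Applying $\Lim$ also to the coefficients in (2) and (3), we obtain all assertions modulo $\fm^N$ for every $N$. They then hold exactly, because an inverse system of non-empty finite dimensional affine spaces has non-empty limit.
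\end{proof}

Let the polynomial ring $\Lambda[\vartheta]$ act on $M$ by $\vartheta_i\mapsto\partial_i$. By (2) and Nakayama's lemma, each $F_kM$ is finitely generated over this ring, and
\[
R:=F_0M=\Lambda[\vartheta]\,I\cong\Lambda[\vartheta]/\fa
\]
for a homogeneous ideal $\fa$. The functions $I_{\vartheta^\mu}$ have linearly independent constant terms, since $[D_J]\ne0$ in $H_D^*(\cY)$. So they form a $\Lambda$-basis of $R$, and $R/\fm R$ is the Stanley-Reisner ring of the dual complex. The structure constants of $R$ come from invariants with only ordinary insertions, so they lie in $\Lambda_0$. Thus $\Proj R\subset\PP^{\ell-1}$ is a flat family over $\Lambda_0$. Denote its generic fiber by $Z$.

\begin{lemma}
\label{lem:levelzero}
Let $H_{\rm inv}$ be the image of $H^{\rm ev}(\cY)$ in $H^{\rm ev}(Y)$. Taking the $H^{\rm ev}(Y)$-component and applying $L_Y$ gives an isomorphism
\[
M_0\Big/\sum_i\alpha_iM_1\cong H_{\rm inv}\otimes\Lambda .
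\]
It turns $\delta_j$ into the A-model connection and maps $F_kM_0$ onto $H^{\le2k}_{\rm inv}\otimes\Lambda$.
\end{lemma}
\begin{proof}
The Clemens-Schmid sequence $H_D^k(\cY)\to H^k(\cY)\to H^k(Y)$ is exact also for orbifolds (see \cite{KL}). The first group has weights $\ge k$ and the second has weights $\le k$. So the kernel of the restriction is spanned by the Gysin images of the $H^{k-2}(D_i)$. Choose a graded complement of this kernel. By Proposition \ref{prop:solutions}\,(3) and Nakayama's lemma, the image of $F_kM_0$ in the quotient is spanned by the $I_x$ with $x$ in the complement and $w(x)\le k$. Now use Proposition \ref{prop:solutions}\,(1).
\end{proof}

\subsection{Periods of the Formal Family}
For the rest of this section assume that $Z$ is smooth and geometrically connected, that it has a volume form $\Omega$, and that $H^0(\Omega^1_Z)=0$. Let $\cN$ be its normal bundle in $\PP^{\ell-1}$ and let $\widehat Z\subset\mathbb A^\ell\setminus0$ be the cone over $Z$. Regard $M_K=M\otimes K$ as a right $D$-module on $\mathbb A^\ell=\operatorname{Spec}K[\vartheta]$, with $\partial/\partial\vartheta_i$ acting as $\alpha_i$. Let $F'_k\subset F_kM_K$ be the $K[\vartheta]$-span of the $\alpha^vI$ with $|v|\le k$.

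View $\alpha_i$ as a section of $\cN(-1)$. Then $\alpha^vI\mapsto\alpha^v$ defines a surjection of sheaves on $\PP^{\ell-1}$
\begin{equation}
\label{eq:symbol}
F_k'/F'_{k-1}\longrightarrow\Sym^k\cN .
\end{equation}
It is well defined, because multiplying an element of $F'_k$ by $k$ elements of $\fa$ gives $I$ times the value of its symbol on their differentials.

\begin{lemma}
\label{lem:count}
The kernel of \eqref{eq:symbol} and the quotient $F_kM_K/F_k'$ are supported in dimension $\le d-2$.
\end{lemma}
\begin{proof}
Put $c=\ell-n$ and $s_k(c)=\binom{c+k-1}{k}$. Let $\mathsf v$ be the number of $d$-simplices of the dual complex. Then $\deg Z=\mathsf v$, and there are $n\mathsf v/2$ simplices of dimension $d-1$.

By Proposition \ref{prop:solutions}\,(3), induction on $|v|$ and Nakayama's lemma, $F_kM_L/F_{k-1}M_L$ is spanned by those $\alpha^vI_x$ with $|v|+w(x)=k$ for which either $x$ is exceptional or $\supp v\cap\supp\mu=\emptyset$. We count them for $L\to\infty$.
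\begin{itemize}
\item The states with $\#\supp\mu\le n-2$ contribute $O(L^{d-2})$. By \eqref{eq:exceptional} they include all exceptional states.
\item If $\#\supp\mu=n$, the stratum is a point and $w=0$. These contribute $s_k(c)\,\mathsf v\binom{L+k-1}{d}$.
\item If $\#\supp\mu=n-1$, the stratum is a connected curve and $w=0$ or $1$. These contribute $(s_k(c+1)+s_{k-1}(c+1))\frac{n\mathsf v}{2}\frac{L^{d-1}}{(d-1)!}+O(L^{d-2})$.
\end{itemize}
Since $s_k(c+1)-s_k(c)=s_{k-1}(c+1)$, the total is
\begin{equation}
\label{eq:count}
s_k(c)\,\mathsf v\,\frac{(L+k)^d}{d!}+s_{k-1}(c+1)\,n\mathsf v\,\frac{L^{d-1}}{(d-1)!}+O(L^{d-2}).
\end{equation}
On the other hand, $K_Z$ is trivial, so $\cN(-1)$ has rank $c$ and determinant $\cO(n)$. Its $k$-th symmetric power has rank $s_k(c)$ and determinant $\cO(ns_{k-1}(c+1))$. By Riemann-Roch, $\chi(\Sym^k\cN\otimes\cO(L))$ is also given by \eqref{eq:count}.

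Sum over the indices up to $k$. The count bounds the Hilbert function of $F_kM_K$ from above, and \eqref{eq:symbol} bounds that of its submodule $F'_k$ from below. The two bounds differ by $O(L^{d-2})$, which proves both claims.
\end{proof}

Let $\cA\subset H^{\rm ev}(Y)\otimes K_0$ be the span of $\unit$ and its iterated covariant derivatives along the $\delta_j$, at the parameter $\tau(q)$. We write $\delta_j$ also for the covariant derivatives on both sides.

\begin{theorem}
\label{thm:formal}
Assume that some Yukawa coupling $\QB(\Omega,\delta_{j_1}\cdots\delta_{j_d}\Omega)$ is non-zero. Then there is $f\in K_0^\times$ such that $\unit\mapsto f^{-1/2}\Omega$ extends to a flat map
\[
\Phi\colon\cA\longrightarrow f^{-1/2}H^d_{\rm dR}(Z/K_0)
\]
which preserves the Hodge filtrations and the pairings.
\end{theorem}
\begin{proof}
A vector field tangent to $\widehat Z$ has zero symbol in $\cN$. By Lemma \ref{lem:count} it maps $I$ into $\cO_{\widehat Z}I$ outside codimension two. This makes the trivial line bundle $\cO_{\widehat Z}I$ a right $D$-module outside codimension two, hence on all of $\widehat Z$. Identify it with $\omega_{\widehat Z}$ by sending $I$ to the scale invariant volume form with residue $\Omega$. The two $D$-module structures differ by a scale invariant regular $1$-form on $\widehat Z$. Such a form descends to $Z$, because $c_1(\cO_Z(1))\ne0$, so it vanishes.

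By Kashiwara's equivalence and Lemma \ref{lem:count}, $M_K$ is therefore isomorphic to the direct image $i_+\omega_{\widehat Z}$ at the generic point of $\widehat Z$. Give $i_+\omega_{\widehat Z}$ the order filtration with $F_0=\omega_{\widehat Z}$. By the same lemma, elements of $F_kM$ become sections of $F_ki_+\omega_{\widehat Z}$ that are regular outside codimension two. They are regular everywhere, since this sheaf is an iterated extension of vector bundles on $\widehat Z$.

Elements of level zero are scale invariant and descend to $\PP^{\ell-1}$. The Spencer complex $[\,\cdots\to F_{k-1}i_+\omega_Z\otimes T_{\PP}\to F_ki_+\omega_Z]$ is quasi-isomorphic to $\Omega_Z^{\ge d-k}[d]$. So we obtain maps
\[
\Phi_0\colon F_kM_0\longrightarrow H^0(\PP^{\ell-1},F_ki_+\omega_Z)\longrightarrow F^{d-k}H^d_{\rm dR}(Z/K),\qquad\Phi_0(I)=\Omega .
\]
For $y\in M_1$, the element $\alpha_iy$ is the Spencer differential of $y\otimes\partial/\partial\vartheta_i$, so $\Phi_0(\alpha_iy)=0$. By Lemma \ref{lem:levelzero}, $\Phi_0$ is a filtered map on $H_{\rm inv}\otimes K\supset\cA$.

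At the generic point, $\delta_j$ acts on $i_+\omega_{\widehat Z}$ in two ways: through $M$, and by the Lie derivative, which induces the Gauss-Manin connection. The difference is a $D$-linear endomorphism, hence a scalar $\eta_j\in K$. Thus $\Phi_0\delta_j=(\delta_j+\eta_j)\Phi_0$.

Since $\Phi_0$ is filtered and $H^{2d}(Y)$ has dimension one, $\QB(\Omega,\Phi_0x)=f\QA(\unit,x)$ for some scalar $f$. It is a ratio of Yukawa couplings, so $f\in K_0^\times$. Put $B(x,y)=f^{-1}\QB(\Phi_0x,\Phi_0y)$ and $\epsilon_j=-2\eta_j-\delta_j\log f$. Then
\[
B(\unit,y)=\QA(\unit,y),\qquad\delta_jB(x,y)=B(\delta_jx,y)+B(x,\delta_jy)+\epsilon_jB(x,y).
\]
By induction, $B(\delta_j^k\unit,y)=\QA((\delta_j-\epsilon_j)^k\unit,y)$. Take $k=d+1$ and $y=\unit$. As both pairings are $(-1)^d$-symmetric, we get $(d+1)\epsilon_j\QA(\delta_j^d\unit,\unit)=0$. The last factor is non-zero because $p_j$ is ample. So $\epsilon_j=0$. Hence $\Phi=f^{-1/2}\Phi_0$ is flat and $B=\QA$ on $\cA$. Being flat and determined by $\Phi(\unit)$, the map takes values in $f^{-1/2}H^d_{\rm dR}(Z/K_0)$.
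\end{proof}

The next lemma is needed only for Theorem \ref{thm:lattice}. A $(d-1)$-simplex $\rho$ of the dual complex gives a curve $D_\rho\subset\cY$. It also gives a component $\PP^\rho$ of the double locus of the central fiber of $\Proj R$. Put $q^{D_\rho}=\prod_jq_j^{p_j\cdot D_\rho}$.

\begin{lemma}
\label{lem:node}
At the generic point of $\PP^\rho$, the family $\Proj R$ is formally given by an equation $xy=g$, where $g$ is $q^{D_\rho}$ times a unit.
\end{lemma}
\begin{proof}
Let $+$, $-$ be the two vertices adjacent to $\rho$. Localize $\Lambda[\vartheta]$ at the prime generated by $\fm$ and the $\vartheta_i$, $i\notin\rho$. The completion of $R$ there is a deformation of a node. So it equals $\Bbbk[\![q^{1/e},x,y]\!]/(xy-g)$ with $\Bbbk=\C(\vartheta_i:i\in\rho)$, $g\in\Bbbk[\![q^{1/e}]\!]$, and $x\equiv\vartheta_+$, $y\equiv\vartheta_-$ modulo $\fm$. We have $g\neq0$ since $Z$ is smooth.

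Modulo $\fm$, the localization of $F_1M$ is spanned by terms whose support contains $\rho$. Among these, the only states of weight one are point classes on $D_\rho$, and $I_{[{\rm pt}]_\mu}\equiv\alpha_+\vartheta_+\vartheta^\mu I$. Proposition \ref{prop:solutions}\,(2), (3) and Nakayama's lemma show that $I$ and the $\alpha_iI$, $i\notin\rho$, generate the localization. They also give
\[
\delta_jI=f_0I+\sum_{i\notin\rho}f_i\,\alpha_iI,\qquad f_+\equiv(p_j\cdot D_\rho)\vartheta_+,\quad f_i\equiv0\ \ (i\ne0,+)\pmod\fm .
\]
Multiplying by elements of $\fa$, we see that the derivation $\delta_j+\sum_if_i\,\partial/\partial\vartheta_i$ preserves $\fa$. Apply it to $xy=g$ and take the constant term in the basis $1,x^k,y^k$. This gives $\delta_jg\in(p_j\cdot D_\rho+\fm)g$ for all $j$, and the claim follows.
\end{proof}

\section{Mirror Theorem for a Toric Degeneration}
We return to a Batyrev pair. We construct a degeneration of $Y$ and identify $\Proj R$ over the toric locus.

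\subsection{Construction of the Degeneration}
Let $P=\{u\in\bN_\R:\langle m,u\rangle+h(m)\ge0\ \text{for all }m\}$ be a lattice polytope with normal fan $\check\Sigma$. Here $h$ is a strictly convex piecewise linear function on $\check\Sigma$. Put $\widehat m=(m,h(m))$. For a large integer $k_0$ set
\[
\widehat\Delta=\{(y,k)\in\Delta^*\times\R:\ h(y)\le k\le k_0\}.
\]
The normal fan of $\widehat\Delta$ lies in $\bN_\R\oplus\R$. Its rays are spanned by $(0,-1)$ and by the vertices of $\Delta\times\{0\}$ and of $P\times\{1\}$. An edge $[m,m']$ of the triangulation $\check\Sigma$ determines a codimension two face $P_{mm'}$ of $P$. It also determines the face $\Delta_{mm'}$ of $\Delta$ on which $m=m'=-1$. The normal cone of $[\widehat m,\widehat m']$ is spanned by $P_{mm'}\times\{1\}$ and $\Delta_{mm'}\times\{0\}$.

After dilating $P$, we can refine the normal fan to a projective simplicial fan $\widehat\Sigma$ with the following properties.
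\begin{itemize}
\item[(a)] Its rays are $(0,-1)$, the $(b,0)$, and the $(u_i,1)$, where $\partial P\cap\bN=\{u_1,\dots,u_\ell\}$. It induces $\Sigma$ on $\bN_\R\times\{0\}$ and a unimodular triangulation on $\partial P$.
\item[(b)] For each edge $[m,m']$ and each $b\in\Delta_{mm'}$, some $(d-1)$-simplex $\rho\subset P_{mm'}$ spans a cone together with $(b,0)$.
\end{itemize}
To see this, we subdivide each cone by heights on the rays. On the $(b,0)$ take heights $\omega$ inducing $\Sigma$. Condition (b) holds for $(\rho,b)$ if $b$ is the unique minimum on $\Delta_{mm'}$ of $\omega$ minus the slope of the heights on $\rho$. For given $b$ this is a non-empty open condition on the slope. So choose first a rational piecewise linear function on $\partial P$, convex on each face, which has the finitely many required slopes on each $P_{mm'}$. It suffices to take height zero at the vertices of $P$, and suitable very negative heights at finitely many interior points of each $P_{mm'}$. By the Knudsen-Mumford-Waterman theorem \cite[Chapter III]{KKMS}, some dilate of the resulting subdivision has a projective unimodular refinement. A small generic perturbation of the heights inducing this refinement gives $\widehat\Sigma$.

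Let $\widehat X\to\PP^1$ be the toric orbifold of $\widehat\Sigma$, and let $\cY\subset\widehat X$ be a general hypersurface with Newton polytope $\widehat\Delta$. By Bertini's theorem it is transverse to all toric strata. Over a disc around $s=0$ its class is $\sum_bD_b$, while $\sum_iD_i$ is the fiber. So $K_\cY$ is trivial. The stratum of a simplex of $\partial P$ meets $\cY$ in a general hypersurface, whose Newton polytope is either a primitive segment $[0,\widehat m]$ or has dimension $\ge2$. This intersection is thus irreducible. Strata of simplices through the interior of $P$ miss $\cY$. Hence $\cY$ satisfies the assumptions of Section \ref{sec:root}, with dual complex $\partial P$.

The divisor $Y\cap D_b$ can be reducible only when $b$ is interior to a face dual to an edge of $\Delta^*$. Its components then correspond to the roots of the edge polynomial. These roots have distinct integral orders in $s$, one for each segment $[m,m']$ of the edge. So every component $E$ of $Y\setminus Y^\circ$ extends to a divisor $E$ on $\cY$, which is algebraic over an \'etale neighbourhood of $s=0$. Write $b_E$ for the point with $E\subset D_{b_E}$.

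\begin{lemma}
\label{lem:curves}
Let $\mathsf G=\Q$ or $\Q/\Z$, and let $H=\sum_Eh_EE+\sum_ih_iD_i$ have coefficients in $\mathsf G$. If $H\cdot D_\rho=0$ for all $(d-1)$-simplices $\rho$, there is a homomorphism $\psi\colon\bN\oplus\Z\to\mathsf G$ with $h_E=\psi(b_E,0)$ and $h_i=\psi(u_i,1)$.
\end{lemma}
\begin{proof}
The intersection numbers of $D_\rho$ with the toric divisors give a linear relation among the rays. The condition $H\cdot D_\rho=0$ says that the coefficients of $H$ satisfy this relation.

If $\rho$ is interior to the facet of $P$ normal to $m$, the relation involves only the vertices of the two adjacent simplices. So on this facet the $h_i$ are the values of a homomorphism $\psi_m\colon\widehat m^\perp\to\mathsf G$. For an edge $[m,m']$, the triangle with vertices $0,m,m'$ contains no other lattice points, so it is unimodular. Hence $\psi_m$ and $\psi_{m'}$ glue to a homomorphism $\psi_{mm'}$ on $\widehat m^\perp+\widehat m'^\perp=\bN\oplus\Z$.

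Take $\rho$ and $b$ as in (b). The curve $D_\rho$ is a line meeting the rest of the toric boundary transversally in three points. Two lie on the adjacent vertical divisors. The third lies on a component $E\subset D_b$; if there are several components, it is the one belonging to the segment $[m,m']$. So $h_E=\psi_{mm'}(b_E,0)$, and every $E$ occurs in this way.

Two edges $[m,m']$, $[m,m'']$ of a triangle of $\check\Sigma$ lie in the facet dual to some vertex $b$ of $\Delta$, and $Y\cap D_b$ is irreducible. So $\psi_{mm'}$ and $\psi_{mm''}$ agree on $\widehat m^\perp+\Z(b,0)=\bN\oplus\Z$. It follows that all $\psi_{mm'}$ coincide.
\end{proof}

\subsection{The Toric Locus}
Take generators of $H^2(Y;\Z)$ and extend them to $\cY$ as above. Add each of them, and its negative, to sufficiently ample classes of $\widehat X$. In this way we obtain relatively ample line bundles $p_1,\dots,p_{\kappa}$, $\kappa=2\kappa'$, with two properties. Their restrictions generate $H^2(Y;\Z)$. The sums $A_j=p_j+p_{\kappa'+j}$ come from ample line bundles on $\widehat X$ which span $H^2(\widehat X;\Q)$. The \emph{toric locus} is
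\[
T=\{q_j=q_{\kappa'+j}\ \text{ for }1\le j\le\kappa'\}.
\]
Choose Laurent monomials $a_b$, $a_i$ on $T$ with $\sum_jA_j\log q_j=\sum_bD_b\log a_b+\sum_iD_i\log a_i$.

\begin{proposition}
\label{prop:toric}
The parameters \eqref{eq:slice} can be chosen so that, on $T$, we have $\tau(q)=\varsigma(a)$ and the generic fiber of $\Proj R$ is $\chY_a$, embedded by $\vartheta_i=a_it^{u_i}$.
\end{proposition}
\begin{proof}
The stack $\cY_r$ is a hypersurface in the toric stack obtained from $\widehat X$ by replacing $(u_i,1)$ with $r(u_i,1)$. Its line bundle is nef and pulled back from the coarse space. Put $\overline D_b=D_b$, $\overline D_i=D_i/r$ and $\xi=\sum_bD_b$. For $u\in LP\cap\bN$ define an $H_r$-valued series
\[
I^{u,L}=\sum_{\lambda,v}\ \prod_ba_b^{\lambda_b+\frac{D_b}z}\prod_i\frac{a_i^{r\lambda_i+v_i+\frac{D_i}z}\alpha_i^{v_i}}{v_i!\,z^{v_i}}\ \prod_{k=1}^{|\lambda|}(\xi+kz)\prod_{j\in\{b\}\cup\{i\}}\frac{\prod_{k\le0,\,k\equiv\lambda_j}(\overline D_j+kz)}{\prod_{k\le\lambda_j,\,k\equiv\lambda_j}(\overline D_j+kz)}\,\unit_{\{-\lambda\}} .
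\]
Here $|\lambda|=\sum_b\lambda_b$, the congruences are modulo $\Z$, and $\unit_{\{-\lambda\}}$ is the unit of the sector with ages $\{-\lambda_j\}$. The sum is over rational $\lambda$ and $v\in\Z_{\ge0}^\ell$ satisfying
\begin{equation}
\label{eq:relation}
\sum_b\lambda_b(b,0)+\sum_i(r\lambda_i+v_i)(u_i,1)+(u,L)=0,
\end{equation}
for which $\sigma=\{j:\lambda_j\notin\Z_{\ge0}\}$ is a cone whose closed stratum meets $\cY$. Each term is supported on this stratum, so the last condition only discards terms that vanish on $\cY_r$.

Because the stratum meets $\cY$, the face of $\widehat\Delta$ dual to $\sigma$ contains some $\widehat m$. Then $\widehat m(b,0)\ge-1$ and $\widehat m(u_i,1)\ge0$, with equality on $\sigma$. Applying $\widehat m$ to \eqref{eq:relation}, we find that $|\lambda|$ is an integer $\ge\widehat m(u,L)$. So $|\lambda|\ge0$, and $|\lambda|\ge1$ when $u$ is interior to $LP$.

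The series $I^{0,0}$ is the part in fiber degrees of the $I$-function extended by the vectors $(u_i,1)$. By the mirror theorem for convex complete intersections in toric stacks \cite{CCIT}, the extended $I$-function lies on Givental's cone. We may discard the other degrees, because fiber classes form a face of the Mori cone. Since $I^{0,0}$ has degree zero, it is of the form $F(q)\unit+O(z^{-1})$. Therefore $I^{0,0}/F$ is the $J$-function of $\cY_r$ at a parameter $\sum_jA_j\log q_j+\sum_i\alpha_i\vartheta_i+\tau'_r$. We use this series $\tau_r'(q_1,\dots,q_{\kappa'},\alpha)$ in \eqref{eq:slice}. On $Y$ only the terms with $v=0$ and all $\lambda_i=0$ survive. They form the $I$-function of $Y$. So $\tau(q)$ is independent of $r$ and equals $\varsigma(a)$ on $T$.

We have the identities
\[
z\partial_iI^{u,L}=a_iI^{u+u_i,L+1},\qquad I^{u,L}=\sum_ba_bI^{u+b,L}\quad\text{for $u$ interior to $LP$}.
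\]
The first is a shift of $v$. For the second, the term of $a_bI^{u+b,L}$ with index $\lambda-\be_b$ is $(D_b+\lambda_bz)/(\xi+|\lambda|z)$ times the term of $I^{u,L}$ with index $\lambda$. These ratios add up to one.

The homogeneous co-ordinate ring of $\chY_a$ is
\[
R^a=\bigoplus_L\ \langle t^u:u\in LP\rangle\big/(1-W_a)\langle t^u:u\in\operatorname{int}LP\rangle .
\]
By the two identities, the kernel of the map $\C(T)[\vartheta]\to R^a$, $\vartheta_i\mapsto a_it^{u_i}$, annihilates $I^{0,0}$. By Proposition \ref{prop:solutions}\,(4) it annihilates $I|_T$. So the fiber of $R$ at the generic point of $T$ is a quotient of a subring of $R^a$. Both rings have dimension $\#(\partial(LP)\cap\bN)$ in degree $L>0$, since the triangulation is unimodular. Hence they are equal.
\end{proof}

In particular $Z$ is a smooth deformation of $\chY_a$. Its Yukawa coupling is non-zero, because it is non-zero on $T$ by Theorem \ref{thm:ambient}. So Theorem \ref{thm:formal} and Lemma \ref{lem:node} apply.

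\section{Equality of Periods}
We now replace the formal family by an analytic one. We use P\l oski's theorem \cite{Plo}: if $\hat u(q)$ is a formal solution of a system of convergent equations $G(q,u)=0$, there are a convergent solution $u(q,y)$, depending on additional variables $y$, and formal series $\hat y(q)$ without constant term, such that $\hat u(q)=u(q,\hat y(q))$.

\begin{theorem}
\label{thm:periods}
Under the assumptions of Theorem \ref{thm:main}, there is a family $\{Z_q\}$ satisfying (1) and (2) of that theorem. Every period of $\Omega_q$ is a complex linear combination of A-periods. The classes dual to $C_\cE$ and $C_{\cE'}$ have $\QB$-pairing $\chi(\cE,\cE')$. At a general point of each $\PP^\rho\subset Z_0$, the family is given by $xy=q^{D_\rho}\cdot({\rm unit})$.
\end{theorem}
\begin{proof}
\emph{Step 1: an algebraic variation.}
Suppose that $\zeta=\sum_j\zeta_j\delta_j$, $\zeta_j\in K_0$, has zero Kodaira-Spencer class. Then all Yukawa couplings involving $\zeta$ vanish. By Theorem \ref{thm:formal} the same is true in the A-model, and the hard Lefschetz theorem gives $\zeta\tau=0$. So the Kodaira-Spencer map of $Z$ has rank at least $h^{1,1}(Y)$. By \eqref{eq:hodge} it is surjective.

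Let $\varphi$ be the map from $\operatorname{Spec}\Lambda_0$ to the Hilbert scheme. Let $B$ be an affine neighbourhood of $\varphi(0)$ in the closure of its image. Choose a non-zero function $\mathfrak d$ on $B$ such that $B$ and the fibers are smooth where $\mathfrak d\ne0$. Over this open set, let $V$ be the flat subbundle of the middle cohomology generated by the line $F^d$. By Deligne's semisimplicity theorem \cite{Del2}, $V$ is an irreducible complex subvariation.

Near a general point, the family over $B$ is pulled back by a submersion from the smooth Kuranishi space. So vector fields with zero Kodaira-Spencer class preserve the span of the derivatives of $\Omega$ of order $\le k$. By induction on $k$, the $\delta_j$ suffice to generate these spans. Hence $\Phi$ maps $\cA$ onto $f^{-1/2}\varphi^*V$.

\emph{Step 2: an analytic family.}
Let $f_1,\dots,f_t\in\Lambda_0$ be the irreducible factors of $\mathfrak d\circ\varphi$ and of $f$, other than the $q_j$. The restriction $\varphi_T$ of $\varphi$ to $T$ is convergent, since by Proposition \ref{prop:toric} it is a rational map. Apply P\l oski's theorem to the identities expressing the following facts, with all formal series in them regarded as unknowns:
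\begin{itemize}
\item $\varphi$ takes values in $B$ and agrees with $\varphi_T$ on $T$;
\item $\mathfrak d\circ\varphi$ is a unit times a product of powers of the $q_j$ and $f_i$;
\item at the generic point of $\PP^\rho$, $q^{D_\rho}$ lies in the ideal of the relative singular locus (Lemma \ref{lem:node}).
\end{itemize}
We obtain a flat family over a neighbourhood $U'$ of the origin in the $(q,y)$-space, and analytic functions $f_i(q,y)$. The original data are their restrictions to the \emph{formal section} $y=\hat y(q)$. In particular the germs $f_i(q,y)$ are irreducible. For $q\in T$ the family is Batyrev's and is independent of $y$. The function $g$ in the local equation along $\PP^\rho$ divides $q^{D_\rho}$. Restriction to the formal section shows that the quotient is a unit.

\emph{Step 3: extension.}
Let $\mathbb V$ be the pull-back of $V$, twisted by the sign local system of $f^{1/2}$. Consider its Deligne extension \cite{Del1}. This is a coherent sheaf on $U'$, which is a logarithmic connection wherever the divisor $\prod q_j\prod f_i=0$ is smooth. By regularity, algebraic sections of $V$ are meromorphic sections of this sheaf.

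On the formal section, $f_i$ is a uniformizer of the valuation ring $(\Lambda_0)_{(f_i)}$, and the other factors are units. So the formal section meets the smooth part of $\{f_i=0\}$ transversally, and the residue along this divisor can be calculated on the section. The same holds for $\{q_j=0\}$. By Step 1, on the section $\mathbb V$ is a subquotient of the A-model connection. Hence the residue is zero along $f_i=0$ and nilpotent along $q_j=0$.

The Galois conjugates of $\mathbb V$ have local monodromies of the same kind, and the sum of their isotypic components is a polarized variation over $\Z$. We may therefore apply the extension and nilpotent orbit theorems \cite{Sch}. They show that $\mathbb V$ extends to $\{\prod q_j\neq0\}$, and that $F^d$ has a generator of the form
\[
\Omega'=\exp\Bigl(\sum_j\mathsf N_j\log q_j\Bigr)\,\omega(q,y),\qquad\omega(0,0)\ne0 .
\]
Here $\omega$ is holomorphic with values in the space $V_\infty$ of multi-valued flat sections, and the $\mathsf N_j$ are nilpotent. Wherever the fibers are smooth, $\mathbb V$ embeds in their cohomology up to a sign character, and $\Omega'$ is the class of a volume form.

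\emph{Step 4: canonical co-ordinates.}
Use the frame $L_Y$ on the A-side. Flat subspaces and flat maps are then constant. So $\cA$ corresponds to a subspace $\cA_\infty\subset H^{\rm ev}(Y)$, and $\Phi$ to a surjection $\Phi_\infty\colon\cA_\infty\to V_\infty$. This map preserves the pairings and turns $p_j$ into $\mathsf N_j$. The space $\cA_\infty$ contains all coefficients of $q^{-p}J$, in particular $\unit$. So it contains the subring generated by $H^2(Y)$. This subring includes $H_{\rm amb}$, $H^{2d-2}(Y)$ and $H^{2d}(Y)$.

On the formal section, $\Phi_\infty J(\tau(q))$ is a multiple of $\Omega'$. The factor is a unit, because $\omega(0,0)\ne0$ and $\Phi_\infty\unit\neq0$. Hence the holomorphic function $\QB(\Omega',\Phi_\infty[{\rm pt}])$ is a unit. Rescale $\Omega'$ so that this function equals $\QA(\unit,[{\rm pt}])$. Then $\Omega'=\Phi_\infty J(\tau(q))$ on the formal section. Define an $H^2(Y)$-valued function $\tilde\tau$ by
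\[
\QA(\tilde\tau,\gamma)=\QB(\Omega',\Phi_\infty\gamma),\qquad\gamma\in H^{2d-2}(Y).
\]
It equals $\sum_jp_j\log q_j$ plus a holomorphic function, and it restricts to $\tau(q)$ on the formal section. After multiplying the $q_j$ by units, we may assume $\tilde\tau=\sum_jp_j\log q_j$.

Near a smooth fiber, $\Omega'$ and $\tilde\tau$ are pulled back from the Kuranishi space. This space has dimension $h^{1,1}(Y)$, and $\tilde\tau$ is a submersion. So $\tilde\tau$ is a co-ordinate system on the Kuranishi space, and $\Omega'$ is independent of $y$. It can therefore be read off on the formal section:
\begin{equation}
\label{eq:OmegaJ}
\Omega'=\Phi_\infty J\Bigl(\sum_jp_j\log q_j\Bigr).
\end{equation}
Let $\{Z_q\}$ be the restriction of the family to $y=0$, and put $\Omega_q=\Omega'$. Its Kodaira-Spencer map is surjective, since $\tilde\tau$ is still a submersion. Over $T$ the family did not depend on $y$ in the original co-ordinates. So neither did $\tilde\tau$, and $\tilde\tau=\varsigma(a)$ there. This proves (1).

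\emph{Step 5: integral cycles.}
Over $T$, both $\Phi=\Phi_\infty L_Y^{-1}$ and $\Mir$ are flat embeddings of $H_{\rm amb}$ in $H^d(\chY_a)$ preserving the pairings. We have $\Phi(\unit)=\epsilon\Mir(\unit)$ for a function $\epsilon$. Comparing Yukawa couplings gives $\epsilon^2=1$. Since $\unit$ generates $H_{\rm amb}$, we get $\Phi=\pm\Mir$.

By Theorem \ref{thm:ambient}, $\Phi\frs(\cO_Y)$ and $\Phi\frs(\cO_{\rm pt})$ are integral over $T$. By flatness they are integral over all of $U^\circ$, which is connected. A loop in $U^\circ$ around $q_j=0$ preserves integral classes. Up to sign it acts by tensoring with $p_j^{\pm1}$. Since the $p_j$ generate $H^2(Y;\Z)$, the class $\Phi\frs(\cE)$ is integral for every line bundle $\cE$. Let $C_\cE$ be a cycle with $\int_{C_\cE}=\QB(\,\cdot\,,\Phi\frs(\cE))$. Then (2) and the remaining claims follow from \eqref{eq:OmegaJ}, because $\Phi_\infty$ preserves the pairings.
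\end{proof}

\section{Calabi-Yau Threefolds}
\label{sec:three}

\subsection{Mirror Isomorphism with Integral Structures}
For $d=3$, line bundles and points generate a subgroup of finite index in $K(Y)$. The index can exceed one; for the quintic, the class of a line is missing. Iritani \cite[Section 6.6]{Iri} treated the quintic using the unimodularity of the intersection form. In general we combine unimodularity with Lemmas \ref{lem:node} and \ref{lem:curves}.

\begin{theorem}
\label{thm:lattice}
Let $d=3$. Then $\Phi\colon H^{\rm ev}(Y)\to H^3(Z_q)$ is an isomorphism of polarized variations of Hodge structure, and it maps $\frs(K(Y))$ onto $H^3(Z_q;\Z)/{\rm torsion}$.
\end{theorem}
\begin{proof}
The ring $H^{\rm ev}(Y)$ is generated by $H^2(Y)$, so $\cA_\infty=H^{\rm ev}(Y)$. The map $\Phi$ preserves the pairings, so it is injective. It preserves the Hodge filtrations, whose ranks agree by \eqref{eq:hodge}. This proves the first claim. By Theorem \ref{thm:periods}, $\Phi\circ\frs$ identifies $K(Y)\otimes\Q$ with $H^3(Z_q;\Q)$. Let $\mathsf L\subset K(Y)\otimes\Q$ be the lattice corresponding to integral cohomology.

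We claim that $c_1(\cE)$ is integral for every $\cE\in\mathsf L$ of rank zero. Let $\mathcal G$ be the graph whose vertices are the $3$-simplices $\sigma$ of $\partial P$ and whose edges are the $2$-simplices $\rho$. Choose a compact torus orbit $\T_\sigma$ in the open part of each component $\PP^\sigma\subset Z_0$. Choose also a compact torus orbit in each $\PP^\rho$ along which the local equation of Theorem \ref{thm:periods} holds. For small $q$ the tori $\T_\sigma$ deform into $Z_q$, and they are joined through the annuli $xy=q^{D_\rho}\cdot({\rm unit})$. This gives a map to $Z_q$ from a $3$-torus bundle $\mathcal T$ over $\mathcal G$.

Let $n_\rho$ be the vanishing circle over the edge $\rho$. For $\rho\subset\sigma$, it generates the kernel of the projection from $H_1(\T_\sigma;\Z)=\Z^\sigma/\Z$ to $\Z^\rho/\Z$. The monodromy $\mathsf M_j$ around $q_j=0$ acts on $\mathcal T$ by twisting $p_j\cdot D_\rho$ times along $n_\rho$ over each edge $\rho$.

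We next identify the class of $\T_\sigma$, working over $T$. The simplex $\sigma$ spans a unimodular maximal cone of $\widehat\Sigma$ together with some $(b,0)$. Use the torus action to make the coefficients $a$ of the generators of this cone equal to one. By ampleness, all other $a_{b'}$ and $a_i$ tend to zero. So $\T_\sigma$ tends to $\{t^b=1,\ |t|=1\}$, and the period of $\Omega_a$ over it tends to $\pm(2\pi\iu)^3$. The class of $\T_\sigma$ is fixed by all $\mathsf M_j$. Hence the $\mathsf M_j$ are unipotent, and this class is a multiple of $C_{\cO_{\rm pt}}$. By the period calculation the multiple is $\pm1$. Thus the class of $\cO_Y$ has degree one on the suitably oriented fibers of $\mathcal T$.

Let $\mathcal H$ be the local system $H^2(\T_\sigma)\cong H_1(\T_\sigma)$ on $\mathcal G$. The kernel of the restriction from $H^3(\mathcal T)$ to the fibers is $H^1(\mathcal G,\mathcal H)$. Regard $n_\rho$ as a cochain supported on the edge $\rho$. The operator $\mathsf M_j-1$ annihilates this kernel. It sends a class of degree one to $\pm\sum_\rho(p_j\cdot D_\rho)n_\rho$, with a sign independent of $j$. Classes of $K(Y)\otimes\Q$ with zero rank and zero $c_1$ are sums of images of products $(\mathsf M_j-1)(\mathsf M_k-1)$, so they restrict to zero on $\mathcal T$. Therefore, if $\cE$ has rank zero and $c_1(\cE)=H|_Y$ with $H\in\sum_j\Q p_j$, then
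\begin{equation}
\label{eq:restriction}
\Phi\frs(\cE)|_{\mathcal T}=\pm\sum_\rho(H\cdot D_\rho)\,n_\rho\quad\text{in }H^1(\mathcal G,\mathcal H\otimes\Q).
\end{equation}

Let $\mathsf G=\Q$ or $\Q/\Z$. A $\mathsf G$-valued function on the vertices of $\partial P$ defines elements $\psi_\sigma\in\mathsf G^\sigma/\mathsf G$. The coboundary of $(\psi_\sigma)$ has the form $\sum_\rho c_\rho n_\rho$. Conversely, if a coboundary has this form, then the $\psi_\sigma$ agree on common faces. They come from a function on the vertices, because $\partial P$ is simply connected. Let $\mathsf C$ be the space of vectors $(c_\rho)$ obtained in this way for $\mathsf G=\Q$. It has dimension at most $\ell-1$. By \eqref{eq:restriction} with $\cE=0$ and $H=D_i$, it contains the vectors $(D_i\cdot D_\rho)_\rho$. These span a space of dimension $\ell-1$, by Lemma \ref{lem:curves} for $\mathsf G=\Q$. So they span $\mathsf C$.

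Now let $\cE\in\mathsf L$ have rank zero. The class \eqref{eq:restriction} is integral, so the cochain on the right is a coboundary modulo $\Z$. Hence $(H\cdot D_\rho)_\rho$ is an integer vector plus an element of $\mathsf C$. After adding a rational combination of the $D_i$ to $H$, all $H\cdot D_\rho$ are integers. By Lemma \ref{lem:curves} for $\mathsf G=\Q/\Z$, the divisor $H$ is an integral divisor plus a rational multiple of a principal one. This proves the claim.

Finally let $\cE\in\mathsf L$ be arbitrary. Its rank $\chi(\cE,\cO_{\rm pt})$ is an integer. By the claim, after subtracting line bundles we may assume that its rank and $c_1$ vanish. Its Euler pairings with all line bundles are integers, so $\ch_2(\cE)$ is integral. On a $6$-manifold, every integral class of degree four is the leading term of the Chern character of a $K$-class, by the Atiyah-Hirzebruch spectral sequence. So $\cE$ differs from an element of $K(Y)$ by a multiple of $\cO_{\rm pt}$. This multiple is an integer because $\chi(\cO_Y,\cE)\in\Z$. Thus $\mathsf L\subset K(Y)/{\rm torsion}$. The Euler form is unimodular on $\mathsf L$ by Poincar\'e duality for $Z_q$, and it is integral on $K(Y)$. So the two lattices coincide.
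\end{proof}

Over $T$, the theorem matches the classes of $K(Y)$ having ambient Chern character with the integral classes in the residue part of $H^3(\chY_a)$. For threefolds this answers Question 1 of \cite{Iri}.

\subsection{Questions and Example}
\begin{question}
For $d\ge4$, does $\Phi$ extend to an isomorphism $\bigoplus_pH^{p,p}(Y)\cong H^d(Z_q)$? Our argument controls only the part generated by the unit.
\end{question}
\begin{question}
Does Theorem \ref{thm:main} hold for hypersurfaces with orbifold singularities? The smoothness of $Z$ was used to show that $\Phi$ preserves the Hodge filtration.
\end{question}

\begin{example}
A general hypersurface of degree $15$ in $\PP(1,1,3,5,5)$ has three singular points of type $\frac15(1,1,3)$. Its crepant resolution $Y$ has two exceptional divisors over each of them. So $h^{1,1}(Y)=7$, while $\dim H^2_{\rm amb}=3$. Theorem \ref{thm:ambient} describes a variation of rank $8$ in three parameters, and its periods do not distinguish the three points. Theorem \ref{thm:lattice} describes the whole variation, of rank $16$ in seven parameters. The structure sheaves of the six exceptional divisors correspond to six integral cycles on the mirror with linearly independent periods.
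\end{example}

\end{document}
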